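\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Spherical integrals at imaginary arguments]{Asymptotic Behavior of Full Rank Spherical Integrals at Imaginary Arguments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Harish-Chandra-Itzykson-Zuber integral of two matrices of full rank when the coupling constant $it$ is imaginary and not assumed to be small. For every $\beta>0$ and for limiting spectral measures $\mu,\nu$ with compact support and finite logarithmic energy, we locate a phase transition. The critical value $t_c$ is the smallest $t$ such that $\mu$ and $\nu$ are the marginals of a density bounded by $t/2\pi$. For $t\geq t_c$ we compute the exponential order of the envelope of the integral, and for $t<t_c$ we show that the envelope is exponentially smaller than the same formula. When $\beta=2$ and the eigenvalues are independent samples, the free energy itself converges for $t \geq t_c$, and so does that of the multiplicative spherical integral. The proof identifies the large $N$ limit of Dunkl operators with a pair of operators whose commutator has rank one.
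\end{abstract}

\maketitle

\section{Introduction}

Let $A$ and $B$ be real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrices of size $N$, and let $z\in\C$. The Harish-Chandra-Itzykson-Zuber integral with coupling constant $z$ is
\begin{equation}\label{hciz}
\int_{\mathcal U_N^\beta}\exp\Big(\frac{\beta N}{2}\,z\Tr(AUBU^*)\Big)dU ,
\end{equation}
where $dU$ is the Haar measure of the orthogonal or unitary group. For real $z$ its behavior at large $N$ is well understood. If $B$ has finite or sublinear rank, it is governed by the $R$-transform \cite{GuiMai,GuiHus,HusKo}. If both matrices have full rank, it is given by the variational problem of Matytsin \cite{Mat}, as was proved by Guionnet and Zeitouni \cite{GuiZei} (see also \cite{HuaMcS,MaiMou}). There is also a multiplicative spherical integral
\begin{equation}\label{mult}
I_N(\bar\theta,X)=\int_{\mathcal U_N^\beta}\prod_{j=1}^N\det([U^*XU]_j)^{\frac{\beta N}{2}(\theta_j-\theta_{j+1})}dU ,
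\end{equation}
where $X$ is positive definite, $[M]_j$ is the upper left $j\times j$ block of $M$ and $\theta_{N+1}=0$. For real arguments of finite support, Mergny and Potters \cite{MerPot} and Husson \cite{Hus} expressed its limit with the $S$-transform.

In all these works the integrand is positive. Harmonic analysis, on the other hand, takes place on the imaginary axis. For $z=it$, the integral \eqref{hciz} is the characteristic function of $UBU^*$. It is the kernel of the Fourier inversion formulas for the spectrum of $A+UBU^*$, and up to explicit factors it gives the characters of the unitary group. Likewise, the spherical Fourier transform on positive definite matrices uses \eqref{mult} at complex $\bar\theta$. Belinschi, Guionnet and Huang \cite{BGH} point out that these formulas cannot be exploited at large $N$, because at complex arguments the asymptotics are only known for matrices of small norm. That regime was treated at the level of formal series by Collins \cite{Col} and analytically by Novak \cite{Nov}, for $\beta=2$. Outside of it, Gross and Matytsin \cite{GroMat} relied on an analytic continuation of the real formula, and Tate and Zelditch \cite{TatZel} showed that the resulting prediction for characters can fail. We do not know of any earlier result for general spectra of full rank and large $t$.

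In this note we determine the strong coupling phase of \eqref{hciz} on the imaginary axis, together with its exact boundary, for every $\beta>0$. The answer does not involve Matytsin's problem. It only depends on the logarithmic energies of the two spectral measures $\mu$ and $\nu$, and it is valid if and only if $\mu$ and $\nu$ admit a coupling with density at most $t/2\pi$. For $\beta=2$, this can be read as an exclusion principle: $\mu$ and $\nu$ are the distributions of the positions and of the momenta of $N$ fermions, and a cell of the phase space holds at most one particle. A count of the same kind underlies Landau's density theorem \cite{Lan}.

For general $\beta$ there is no determinantal formula, and we use Dunkl operators instead. As in \cite{GuiHus,Hus}, we single out one coordinate. Its position $X$ and its momentum $P$ satisfy $[X,P]=i\Pi+O(1/N)$, where $\Pi$ is a projection, and we show that $\Pi$ becomes of rank one in the limit. The coupling of $\mu$ and $\nu$ is then the Pincus principal function of the limiting pair, divided by $2\pi$. This commutation relation is a quantum version of the one of Kazhdan, Kostant and Sternberg \cite{KKS} for the Calogero-Moser system. Its interpretation in terms of incompressible droplets is known in physics \cite{Pol}.

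The results are stated in section \ref{def}. In section \ref{red} we replace the integral by the norm of a truncated Dunkl transform. In section \ref{strong} we treat the case $t\geq t_c$ by constructing functions with prescribed distributions of positions and momenta. The case $t<t_c$ is the object of section \ref{weak}, and section \ref{iid} deals with independent eigenvalues. The value of the limit for $t<t_c$ is only obtained for semicircle laws.

\subsection{Notations}
We fix $\beta>0$ and we let
\[ \kappa=\frac\beta2,\qquad \hbar=\frac1{\kappa N},\qquad d=N+\kappa N(N-1),\qquad w(x)=\prod_{j<l}|x_j-x_l|^{\beta}. \]
For $x\in\R^N$, $|x|$ is the Euclidean norm, $\mu_x=N^{-1}\sum_j\delta_{x_j}$ and $\Delta(x)=\prod_{j<l}(x_j-x_l)$. For a probability measure $\mu$ on $\R$ we write $\mu(u)=\int u\,d\mu$ and
\[ \Sigma(\mu)=\iint\log|x-y|\,d\mu(x)d\mu(y),\qquad \Omega_N(\mu,\delta)=\{x\in\R^N: W_2(\mu_x,\mu)\le\delta\}, \]
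where $W_2$ is the quadratic Wasserstein distance. We denote by $\sigma_v$ the centered semicircle law of variance $v$, by $\mathbb D$ the closed disc of $\R^2$ with center $0$ and area $2\pi$, and by $\cS$ the Schwartz space of $\R^N$. The operator $s_{jl}$ exchanges the variables $x_j$ and $x_l$. The letter $C$ stands for constants that do not depend on $N$.

\section{Definitions and statement of the results}\label{def}

The Dunkl operators are
\[ T_j=\partial_j+\kappa\sum_{l\ne j}\frac{1-s_{jl}}{x_j-x_l},\qquad 1\le j\le N. \]
The Bessel function $\cB(a,\cdot)$ is the unique symmetric entire function such that $\cB(a,0)=1$ and $q(T)\cB(a,\cdot)=q(a)\cB(a,\cdot)$ for all symmetric polynomials $q$. For $a,b\in\R^N$ we let
\[ J_N(a,b)=\cB(a,ib/\hbar). \]
When $\beta=1$ or $2$, $J_N(ta,b)$ is the integral \eqref{hciz} with $z=it$, for matrices with eigenvalues $a$ and $b$.

One cannot expect a limit along every sequence of spectra, because $J_N$ has zeros. For instance if $\beta=2$, $a_j=j/N$ and the $b_j$ are distinct with $b_1-b_2=2\pi/t$, then $J_N(ta,b)=0$ by formula \eqref{det} below. We will therefore consider first the envelope of $|J_N|$, and then its value at typical spectra.

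\begin{defi}
Let $\mu,\nu$ be compactly supported probability measures on $\R$ and $t>0$. We let
\[ \Lambda^+(t)=\lim_{\delta\to0}\limsup_{N\to\infty}\frac{2}{\beta N^2}\log\sup\big\{|J_N(ta,b)|:a\in\Omega_N(\mu,\delta),\ b\in\Omega_N(\nu,\delta)\big\}, \]
and we define $\Lambda^-(t)$ in the same way with a $\liminf$. We also let
\[ t_c(\mu,\nu)=2\pi\inf\big\{\|f\|_\infty: f\text{ is a probability density on }\R^2\text{ with marginals }\mu,\nu\big\}, \]
with $t_c=+\infty$ if there is no bounded $f$.
\end{defi}

When it is finite, this infimum is attained by weak-$*$ compactness. Our main result is the following.

\begin{theo}\label{main}
Let $\beta>0$, let $\mu,\nu$ be compactly supported with $\Sigma(\mu),\Sigma(\nu)>-\infty$, and let
\[ \Lambda_*(t)=-\frac34-\frac12\log t-\frac12\Sigma(\mu)-\frac12\Sigma(\nu). \]
\begin{enumerate}
\item If $t\geq t_c(\mu,\nu)$, then $\Lambda^-(t)=\Lambda^+(t)=\Lambda_*(t)$.
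\item If $t<t_c(\mu,\nu)$, then $\Lambda^+(t)<\Lambda_*(t)$.
\end{enumerate}
\end{theo}

\begin{rem}
By a theorem of Kellerer \cite{Kel}, which we will not use, $t\ge t_c$ holds if and only if
\[ \mu(S)+\nu(T)\le1+\frac{t}{2\pi}|S||T| \]
for all Borel sets $S,T$ of finite Lebesgue measure. For the uniform laws on two intervals of lengths $\ell$ and $\ell'$, one has $t_c=2\pi/(\ell\ell')$.
\end{rem}

In the unitary case the envelope is reached by typical spectra, so that we get a true limit.

\begin{theo}\label{quenched}
Let $\beta=2$ and let $\mu,\nu$ have bounded densities with compact support. Let $a_1,a_2,\dots$ with law $\mu$ and $b_1,b_2,\dots$ with law $\nu$ be independent, and let $a,b\in\R^N$ be made of the first $N$ terms. Then for every $t>0$,
\[ \limsup_{N\to\infty}\frac{\log|J_N(ta,b)|}{N^2}\le\Lambda^+(t)\ \text{ a.s.},\qquad \liminf_{N\to\infty}\frac{\E\log|J_N(ta,b)|}{N^2}\ge\Lambda^-(t). \]
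In particular, if $t\ge t_c(\mu,\nu)$, then $N^{-2}\log|J_N(ta,b)|$ converges in $L^1$ to $\Lambda_*(t)$.
\end{theo}

\begin{cor}\label{cormult}
In the setting of Theorem \ref{quenched}, let $X_N=\mathrm{diag}(e^{a_1},\dots,e^{a_N})$ and $\theta_j=itb_j+\frac{2j-N-1}{2N}$. If $t\geq t_c(\mu,\nu)$, then $N^{-2}\log|I_N(\bar\theta,X_N)|$ converges in $L^1$ to
\[ -\frac34-\frac12\log t-\frac12\Sigma(\nu)-\frac12\iint\log\Big|2\sinh\frac{x-y}2\Big|d\mu(x)d\mu(y). \]
If $t<t_c(\mu,\nu)$, its $\limsup$ is almost surely smaller than this number.
\end{cor}

The real part of $\bar\theta$ in this corollary is the usual shift by $\rho$, so these are the spherical functions that occur in the Plancherel formula. Finally, for semicircle laws we can describe both phases.

\begin{theo}\label{semi}
Let $\beta>0$ and $\mu=\nu=\sigma_1$. Then $t_c=1/2$, and for $t<1/2$, with $r=\sqrt{1-4t^2}$,
\[ \Lambda^-(t)=\Lambda^+(t)=\frac{r-1}{2}-\frac12\log\frac{1+r}{2}=\Lambda_*(t)-\frac12(\operatorname{artanh}r-r). \]
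In particular, $\Lambda_*(t)-\Lambda^\pm(t)$ vanishes like $(t_c-t)^{3/2}$ as $t$ increases to $t_c$.
\end{theo}

Replacing $\mu$ by its image under $x\mapsto tx$ adds $\log t$ to $\Sigma(\mu)$ and divides $t_c$ by $t$. Hence \emph{we take $t=1$ in all the proofs}, and we drop it from the notation.

\section{Reduction to the norm of a truncated Dunkl transform}\label{red}

\subsection{Two known tools}
We let $P_j=-i\hbar T_j$, and $x_j$ also denotes the operator of multiplication by $x_j$. The following facts are classical, see \cite{deJ,Ros99,Ros03}.

\begin{enumerate}
\item[(F1)] The $P_j$ preserve $\cS$, commute, and are symmetric in $L^2(w)=L^2(\R^N,w(x)dx)$. If $\varphi$ is a smooth symmetric function, then $[P_j,\varphi]=-i\hbar\,\partial_j\varphi$. Moreover,
\[ [x_j,P_j]=i\hbar\Big(1+\kappa\sum_{l\ne j}s_{jl}\Big),\qquad [x_j,P_l]=-\frac iN s_{jl}\quad(j\ne l). \]
\item[(F2)] $\cB(a,y)=\int e^{\langle\xi,y\rangle}dm_a(\xi)$ for a probability measure $m_a$ on the convex hull of the permutations of $a$. Also $J_N(a,b)=J_N(b,a)$. In particular $|J_N|\le1$.
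\item[(F3)] The Dunkl transform $\cF$ is a unitary operator of $L^2(w)$. It preserves $\cS$, commutes with permutations, and satisfies $\cF P_j=x_j\cF$ and $\cF x_j=-P_j\cF$. On integrable symmetric functions,
\[ \cF\psi(b)=K_N\int\psi(a)\overline{J_N(a,b)}\,w(a)da,\qquad K_N^{-1}=\int e^{-|x|^2/2\hbar}w(x)dx. \]
For $c>0$, it maps $e^{-c|x|^2/2\hbar}$ to $c^{-d/2}e^{-|x|^2/(2c\hbar)}$.
\item[(F4)] On symmetric functions, the operator $\exp(-s\sum_jP_j^2/2\hbar)$ has the positive kernel
\[ H_s(a,x)=K_Ns^{-d/2}e^{-(|a|^2+|x|^2)/(2s\hbar)}\,\cB\big(a,x/(s\hbar)\big) \]
with respect to $w$. One has $\int H_s(a,\cdot)w=1$, $\int H_s(a,\cdot)^2w=H_{2s}(a,a)$ and
\[ \int H_s(a,x)J_N(x,b)w(x)dx=e^{-s|b|^2/2\hbar}J_N(a,b). \]
\end{enumerate}
By Mehta's integral, $K_N^{-1}=\hbar^{d/2}(2\pi)^{N/2}\prod_{j=1}^N\Gamma(1+j\kappa)/\Gamma(1+\kappa)$. Stirling's formula then gives
\begin{equation}\label{KN}
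\log K_N=\big(\tfrac34+o(1)\big)\kappa N^2 .
\end{equation}

Let $\cH_N\subset\cK_N\subset L^2(w)$ be the spaces of functions that are symmetric in all the variables and in $x_2,\dots,x_N$ respectively. The operators $X=x_1$ and $P=P_1$ act on $\cK_N$. The orthogonal projection of $\cK_N$ onto $\cH_N$ is $\Pi=N^{-1}(1+\sum_{l\ge2}s_{1l})$, so that (F1) reads
\begin{equation}\label{comm}
[X,P]=i\Pi+i\hbar(1-\kappa)\quad\text{on }\cK_N\cap\cS .
\end{equation}
If $W$ is a word in functions of $X$ and $P$, and $W_j$ is the same word in $x_j$ and $P_j$, then
\begin{equation}\label{avg}
\Pi W\psi=\frac1N\sum_{j=1}^NW_j\psi\qquad\text{for }\psi\in\cH_N .
\end{equation}
For a unit vector $\psi\in\cH_N$, we call \emph{positions} of $\psi$ the random measure $\mu_x$ where $x$ has density $|\psi|^2w$. We call \emph{momenta} of $\psi$ the positions of $\cF\psi$.

The second tool is the trace formula of Helton and Howe \cite{HelHow} with the principal function of Pincus \cite{Pin,CarPin}; see \cite{MarPut} for an account.

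\begin{theo}\label{pincus}
Let $X,P$ be bounded self-adjoint operators such that $[X,P]=i\,ee^*$ for a unit vector $e$. There is a compactly supported measurable function $g:\R^2\to[0,1]$ such that for all non-commutative polynomials $F,G$,
\[ \Tr\,[F(X,P),G(X,P)]=\frac i{2\pi}\iint(\partial_xF\,\partial_pG-\partial_pF\,\partial_xG)\,g\,dx\,dp . \]
On the right, $F$ and $G$ are evaluated at commuting variables. If $(X-iP)/\sqrt2$ is the unilateral shift, then $g=\mathbf 1_{\mathbb D}$.
\end{theo}

Suppose that $[F(X,P),G(X,P)]=i\,ee^*$ and that $(F,G)$ has Jacobian $1$ on $\R^2$. Applying the formula to $(F^{k+1},G)$ and to $(F,G^{k+1})$, we get for all $k\ge0$
\begin{equation}\label{marg}
\langle e,F(X,P)^ke\rangle=\frac1{2\pi}\iint F^kg,\qquad \langle e,G(X,P)^ke\rangle=\frac1{2\pi}\iint G^kg .
\end{equation}

\subsection{From the kernel to the operator}
Let $O_N(\delta)\in[0,1]$ be the norm of the operator $\mathbf 1_{\Omega_N(\nu,\delta)}\,\cF\,\mathbf 1_{\Omega_N(\mu,\delta)}$ on $\cH_N$. We let
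\[ \Theta^+=\lim_{\delta\to0}\limsup_{N\to\infty}\frac1{\kappa N^2}\log O_N(\delta)\le0, \]
and we define $\Theta^-$ with a $\liminf$.

\begin{lemma}\label{reduction}
Under the assumptions of Theorem \ref{main}, $\Lambda^\pm=\Lambda_*+\Theta^\pm$.
\end{lemma}

\begin{proof}
Let $S_N(\delta)$ be the supremum of $|J_N|$ on $\Omega_N(\mu,\delta)\times\Omega_N(\nu,\delta)$, and fix $\epsilon>0$. By (F3) and the Cauchy-Schwarz inequality,
\[ O_N(\delta)\le K_NS_N(\delta)\Big(\int_{\Omega_N(\mu,\delta)}w\int_{\Omega_N(\nu,\delta)}w\Big)^{1/2}. \]
For $\eta>0$, the double integral of $\log\max(|x-y|,\eta)$ is a continuous function of the measure for $W_2$, and it decreases to $\Sigma$ as $\eta\to0$. Hence, for $\delta$ small and $N$ large,
\begin{equation}\label{wbound}
w\le e^{\kappa N^2(\Sigma(\mu)+\epsilon)}\quad\text{on }\Omega_N(\mu,\delta).
\end{equation}
This set lies in a ball of radius $C\sqrt N$, so its volume is at most $C^N$. With \eqref{KN}, we obtain $\Lambda^\pm\ge\Lambda_*+\Theta^\pm$.

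For the converse, fix $\delta\le1$ and take $s\le1/4$, $\delta'\le\delta/2$, $a\in\Omega_N(\mu,\delta')$ and $b\in\Omega_N(\nu,\delta')$. We need two estimates on the heat kernel. First, by (F2),
\[ H_s(a,x)\le K_Ns^{-d/2}\exp\big(-\kappa N^2W_2(\mu_a,\mu_x)^2/2s\big). \]
We have $W_2(\mu_a,\mu_x)^2\ge|x|^2/2N-|a|^2/N$, and $W_2(\mu_a,\mu_x)\ge\delta/2$ when $x\notin\Omega_N(\mu,\delta)$. We use each bound on one half of the exponent and get
\[ \int_{\Omega_N(\mu,\delta)^c}H_s(a,\cdot)w\le\tau_N:=s^{-d/2}\exp\Big(\kappa N^2\Big(C-\frac{\delta^2}{16s}\Big)\Big). \]
The same holds for $b$ and $\nu$. From now on $s\le\epsilon$ is fixed, and small enough that $\tau_N\le e^{-\kappa N^2/\epsilon}$ for large $N$.

Second, let $Q$ be the cube $\{x:\max_j|x_j-a_j|\le\eta\}$, with $\eta\le1$. By (F2), $\log\cB(a,\cdot)$ is $|a|$-Lipschitz on $\R^N$. Therefore $H_{2s}(a,x)\ge H_{2s}(a,a)e^{-C\eta\kappa N^2/s}$ on $Q$, and
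\[ H_{2s}(a,a)\le e^{C\eta\kappa N^2/s}\Big(\int_Qw\Big)^{-1}. \]
Let $\ell(y)=\E\log|y+\xi-\xi'|$, where $\xi,\xi'$ are independent and uniform on $[-\eta,\eta]$. By Jensen's inequality, $\int_Qw\ge(2\eta)^N\exp(\kappa\sum_{j\ne l}\ell(a_j-a_l))$. The function $\ell$ is continuous with logarithmic growth. Moreover $\iint\ell(x-y)d\mu(x)d\mu(y)\ge\Sigma(\mu)$, because $\Sigma$ is concave and invariant under translations. Choosing $\eta$ and then $\delta'$ small enough, we get for large $N$
\[ H_{2s}(a,a)\le e^{\kappa N^2(-\Sigma(\mu)+\epsilon)},\qquad H_{2s}(b,b)\le e^{\kappa N^2(-\Sigma(\nu)+\epsilon)}. \]

We now apply the last identity of (F4) in the variable $a$ and restrict the integral to $\Omega_N(\mu,\delta)$. We then do the same in the variable $b$. Since $|J_N|\le1$,
\begin{multline*}
|J_N(a,b)|\le2\tau_Ne^{Cs\kappa N^2}\\
+e^{s|b|^2/2\hbar}\Big|\int_{\Omega_N(\mu,\delta)}\int_{\Omega_N(\nu,\delta)}e^{s|x|^2/2\hbar}H_s(a,x)H_s(b,y)J_N(x,y)w(x)w(y)\,dy\,dx\Big| .
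\end{multline*}
By (F3) and (F4), the last term is at most
\[ e^{Cs\kappa N^2}K_N^{-1}O_N(\delta)\,H_{2s}(a,a)^{1/2}H_{2s}(b,b)^{1/2}. \]
Thus $S_N(\delta')\le e^{C\epsilon\kappa N^2}\big(e^{\kappa N^2\Lambda_*}O_N(\delta)+e^{-\kappa N^2/\epsilon}\big)$ for large $N$, where $C$ does not depend on $\epsilon$ or $\delta$. This gives $\Lambda^\pm\le\Lambda_*+\Theta^\pm$.
\end{proof}

It remains to prove that $\Theta^-=0$ if $t_c\le1$, and that $\Theta^+<0$ otherwise.

\section{Proof in the case $t\geq t_c$}\label{strong}

We look for unit vectors whose positions are close to $\mu$ and whose momenta are close to $\nu$. We start from a Gaussian function, which corresponds to the disc $\mathbb D$, and then we deform it.

\subsection{The Gaussian function}
Let $\psi_0=c_Ne^{-|x|^2/2\hbar}$, normalized in $L^2(w)$. Let $(e_k)_{k\ge0}$ be the canonical basis of $\ell^2(\mathbb N)$, and let $X_\infty,P_\infty$ be the self-adjoint operators such that $(X_\infty-iP_\infty)e_k=\sqrt2\,e_{k+1}$. They satisfy $[X_\infty,P_\infty]=i\,e_0e_0^*$.

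\begin{lemma}\label{ground}
For every non-commutative polynomial $W$,
\[ \lim_{N\to\infty}\big\|\Pi W(X,P)\psi_0-\langle e_0,W(X_\infty,P_\infty)e_0\rangle\psi_0\big\|=0 . \]
\end{lemma}

\begin{proof}
Let $Z_j=x_j+iP_j$ and $Z_j^*=x_j-iP_j$. Let $V_k$ be the space of the functions $q\psi_0$, where $q$ is a polynomial of degree at most $k$. Since $Z_j(q\psi_0)=\hbar(T_jq)\psi_0$, we have $Z_j\psi_0=0$, $Z_jV_k\subset V_{k-1}$ and $Z_j^*V_k\subset V_{k+1}$. By (F1), $\|[Z_j,Z_j^*]\|\le C$. Hence
\[ \|Z_j^*|_{V_k}\|^2\le\|Z_j|_{V_k}\|^2+C\le\|Z_j^*|_{V_{k-1}}\|^2+C . \]
By induction, $Z_j$ and $Z_j^*$ are bounded on each $V_k$, uniformly in $N$.

Let $\psi_k=2^{-k/2}(Z_1^*)^k\psi_0$. As $[Z_2,Z_1^*]=-2s_{12}/N$ and $Z_2\psi_0=0$, we have $\|Z_2\psi_k\|=O(1/N)$. For $k\ge1$, it follows from \eqref{avg} that
\[ \|\Pi\psi_k\|^2=\frac1N\|\psi_k\|^2+\frac{N-1}{N}2^{-k/2}\langle\psi_0,Z_2^k\psi_k\rangle=O(1/N). \]
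By \eqref{comm}, $[Z_1,Z_1^*]=2\Pi+O(1/N)$ on $\cK_N$. Commuting $Z_1$ through $(Z_1^*)^k$, we get $Z_1\psi_k=\sqrt2\,\psi_{k-1}+o(1)$ for $k\geq1$, while $Z_1^*\psi_k=\sqrt2\,\psi_{k+1}$. These are the relations satisfied by the $e_k$. The errors lie in $V_k$, so they remain small when we apply $Z_1$ or $Z_1^*$. By induction on the degree of $W$,
\[ W(X,P)\psi_0=\sum_k\langle e_k,W(X_\infty,P_\infty)e_0\rangle\psi_k+o(1), \]
where the sum is finite. We conclude by applying $\Pi$.
\end{proof}

\subsection{Generalization to an arbitrary density}
We call \emph{shear} a map of the form $(x,p)\mapsto(x,p+u'(x))$ or $(x,p)\mapsto(x-u'(p),p)$, where $u$ is a real polynomial. Let $\lambda_{\mathbb D}$ be the uniform law on $\mathbb D$.

\begin{lemma}\label{shear}
If $\Phi$ is a composition of shears, there are unit vectors $\psi_N\in\cH_N$ whose positions and momenta converge in probability, for $W_2$, to the two marginals of $\Phi_\#\lambda_{\mathbb D}$.
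\end{lemma}

\begin{proof}
Let $M_u$ be the multiplication by $\exp(i\sum_ju(x_j)/\hbar)$, and $M_u'=\cF^*M_u\cF$. These unitary operators preserve $\cS$ and commute with permutations. By (F1) and (F3),
\[ M_u^*(X,P)M_u=(X,P+u'(X)),\qquad M_u'^*(X,P)M_u'=(X-u'(P),P). \]
A suitable product $M$ of such operators therefore satisfies $M^*XM=F(X,P)$ and $M^*PM=G(X,P)$. Here $F,G$ are non-commutative polynomials that do not depend on $N$ and that reduce to the components of $\Phi$ for commuting variables. Each substitution preserves the commutator, so $[F,G]=[X,P]$ as non-commutative polynomials.

Let $\psi_N=M\psi_0$. By \eqref{avg}, the product of $\psi_N$ with $N^{-1}\sum_jx_j^k$ is
\[ \Pi X^k\psi_N=M\,\Pi F(X,P)^k\psi_0 . \]
By Lemma \ref{ground}, the $k$-th moment of the positions thus converges in $L^2$ to $\langle e_0,F(X_\infty,P_\infty)^ke_0\rangle$. By \eqref{marg}, this number is $\int F^kd\lambda_{\mathbb D}$. The same argument with $G$ applies to the momenta. The limiting measures have compact support, so the convergence of the moments implies the convergence for $W_2$.
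\end{proof}

\begin{lemma}\label{approx}
Let $f$ be a compactly supported probability density on $\R^2$ with $f\le1/2\pi$. Then $f$ is a limit for $W_2$ of measures $\Phi_\#\lambda_{\mathbb D}$, where $\Phi$ is a composition of shears.
\end{lemma}

\begin{proof}
Divide the plane into squares of side $\eta$. In each square $Q$ with $\int_Qf>0$, draw a concentric square of area $2\pi(1-\eta)\int_Qf$. Since $f\le1/2\pi$, these squares are disjoint. We join them by a tree of very thin corridors, round the corners, and apply a dilation of ratio close to $1$. This gives a smooth Jordan domain $U_\eta$ of area $2\pi(1+\eta)$, contained in a fixed ball. The uniform law on $U_\eta$ converges to $f$ as $\eta\to0$.

By Moser's theorem \cite{DacMos}, there is a smooth diffeomorphism $\Psi$ from the disc $\sqrt{1+\eta}\,\mathbb D$ onto the closure of $U_\eta$ that preserves area and orientation. The measure $\Psi_\#\lambda_{\mathbb D}$ also converges to $f$. By a theorem of Turaev \cite{Tur}, a smooth symplectic embedding of an open disc into $\R^2$ is a limit, uniformly on compact subsets, of compositions of polynomial H\'enon maps $(x,p)\mapsto(p,-x+u'(p))$. Such a map is a quarter turn followed by a shear, and a quarter turn is a product of three linear shears. We approximate $\Psi$ in this way on $\mathbb D$.
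\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
Assume that $t_c\le1$ and fix $\delta>0$. By Lemmas \ref{shear} and \ref{approx}, there are unit vectors $\psi_N\in\cH_N$ such that $\|\mathbf 1_{\Omega_N(\mu,\delta)}\psi_N\|$ and $\|\mathbf 1_{\Omega_N(\nu,\delta)}\cF\psi_N\|$ tend to $1$. Hence $O_N(\delta)\to1$ and $\Theta^\pm=0$. We conclude with Lemma \ref{reduction}.
\end{proof}

\section{Proof in the case $t<t_c$}\label{weak}

We argue by contraposition. If $O_N$ is not exponentially small, we first find vectors whose positions and momenta converge exactly to $\mu$ and $\nu$. We then extract from them a coupling of $\mu$ and $\nu$.

\subsection{Localizing positions and momenta together}
The following lemma relies on a conjugation argument in the manner of Combes and Thomas \cite{ComTho}.

\begin{lemma}\label{filter}
If $\Theta^+=0$, then along a subsequence there are unit vectors $\psi_N\in\cH_N$ whose positions and momenta converge weakly in probability to $\mu$ and $\nu$.
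\end{lemma}

\begin{proof}
Along a subsequence, there are $\delta_N\to0$ and unit vectors $\varphi_N\in\cH_N$ supported in $\Omega_N(\mu,\delta_N)$ such that $\|\mathbf 1_{\Omega_N(\nu,\delta_N)}\cF\varphi_N\|\ge e^{-o(N^2)}$. Let $v_1,v_2,\dots$ enumerate the real and imaginary parts of the functions $(x-i-1/n)^{-1}$, $n\ge1$. They determine weak convergence. By a diagonal argument, it is enough to fix $L$ and to obtain the convergence of the integrals of $v_1,\dots,v_L$. Let
\[ Y_l=\frac1N\sum_jv_l(P_j)-\nu(v_l),\qquad E=\exp\Big(-\kappa N^2\sum_{l\le L}Y_l^2\Big),\qquad \psi_N=\frac{E\varphi_N}{\|E\varphi_N\|}. \]
The operator $\cF Y_l\cF^*$ is the multiplication by $\mu_x(v_l)-\nu(v_l)$. Therefore $\|E\varphi_N\|\ge e^{-o(N^2)}$, and for $\eta>0$,
\[ \|\mathbf 1_{\{|Y_l|\ge\eta\}}\psi_N\|\le e^{-\kappa N^2(\eta^2-o(1))}. \]
This takes care of the momenta.

For the positions, let $u$ be one of the $v_l$. For $h$ real and small, let $M$ be the multiplication by $\exp(h\kappa N^2(\mu_x(u)-\mu(u)))$. It is bounded, invertible, and preserves $\cS$. By (F1), $MP_jM^{-1}=P_j+ihu'(x_j)$. Each $v_l$ is a combination of two resolvents at distance $1$ from the real axis, so that
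\[ \|MY_lM^{-1}-Y_l\|\le C|h| . \]
Now $E=\E\exp(i\kappa N^2\sum_l\xi_lY_l)$, where the $\xi_l$ are independent centered Gaussian variables of variance $2/(\kappa N^2)$. For bounded operators with $A$ self-adjoint, $\|e^{iA+B}\|\le e^{\|B\|}$. Thus
\[ \|MEM^{-1}\|\le\E\exp\Big(C|h|\kappa N^2\sum_l|\xi_l|\Big)\le2^Le^{C'h^2\kappa N^2}. \]
The condition on the support of $\varphi_N$ gives $\|M\varphi_N\|\le e^{o(N^2)}$. Hence $\|M\psi_N\|\le e^{\kappa N^2(C'h^2+o(1))}$. Using both signs of $h$,
\[ \|\mathbf 1_{\{|\mu_x(u)-\mu(u)|\ge\eta\}}\psi_N\|\le2e^{\kappa N^2(-|h|\eta+C'h^2+o(1))}. \]
This tends to $0$ if $|h|$ is small enough.
\end{proof}

\subsection{The limiting operators}

\begin{lemma}\label{limit}
Let $\mu,\nu$ be compactly supported. Assume that along a subsequence, there are unit vectors $\psi_N\in\cH_N$ whose positions and momenta converge weakly in probability to $\mu$ and $\nu$. Then $t_c(\mu,\nu)\le1$.
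\end{lemma}

\begin{proof}
Consider the $C^*$-algebra of bounded sequences of operators on the spaces $\cK_N$, modulo the sequences that tend to $0$ in norm. Let $\cA$ be the unital $C^*$-subalgebra generated by $\Pi$ and by the resolvents $R_z=(X-z)^{-1}$ and $Q_\zeta=(P-\zeta)^{-1}$, for $z,\zeta\notin\R$. It contains $u(X)$ and $u(P)$ for $u\in C_0(\R)$. All these resolvents preserve $\cS$, so \eqref{comm} gives in $\cA$
\begin{equation}\label{res}
[R_z,Q_\zeta]=i\,Q_\zeta R_z\Pi R_zQ_\zeta=i\,R_zQ_\zeta\Pi Q_\zeta R_z .
\end{equation}

\emph{Step 1: the algebra $\Pi\cA\Pi$ is commutative.} It is generated by the elements $\Pi W\Pi$, where $W$ is a word in the resolvents. For $j\ne l$ we have $[x_j,x_l]=[P_j,P_l]=0$ and $\|[x_j,P_l]\|=1/N$. Hence $\|[W_j,W'_l]\|\le C/N$ for two such words. By \eqref{avg}, $\|[\Pi W\Pi,\Pi W'\Pi]\|\le C/N$.

\emph{Step 2: a representation in which $\Pi$ has rank one.} The limit of $\langle\psi_N,\cdot\,\psi_N\rangle$ along a free ultrafilter is a state of $\Pi\cA\Pi$, that is, a probability measure on its characters. For $u\in C_0(\R)$, the element $\Pi u(X)\Pi$ is the multiplication by $\mu_x(u)$ on $\cH_N$. By assumption it has mean $\mu(u)$ and variance zero in this state. The same is true of $\Pi u(P)\Pi$, with mean $\nu(u)$. So any character $\chi$ in the support of the state satisfies
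\[ \chi(\Pi u(X)\Pi)=\mu(u),\qquad\chi(\Pi u(P)\Pi)=\nu(u),\qquad u\in C_0(\R). \]
Let $\pi$ be the GNS representation of $\cA$ for the state $A\mapsto\chi(\Pi A\Pi)$, with cyclic vector $e$. As $\chi$ is multiplicative,
\[ \|\pi(\Pi A)e-\chi(\Pi A\Pi)e\|^2=\chi(\Pi A^*\Pi A\Pi)-|\chi(\Pi A\Pi)|^2=0 . \]
Therefore $\pi(\Pi)=ee^*$.

\emph{Step 3: $X$ and $P$ become bounded.} Let $\vartheta\in C_c^\infty(\R)$ be real and equal to $1$ on an open interval containing the support of $\mu$. By the Helffer-Sj\"ostrand formula, $\vartheta(x)=\int(x-z)^{-1}m(dz)$ for a compactly supported complex measure $m$ with $\int|\mathrm{Im}\,z|^{-2}|m|(dz)<\infty$. By \eqref{res},
\[ \pi([\vartheta(X),Q_\zeta])=i\,\pi(Q_\zeta)\,B\,\pi(Q_\zeta),\qquad B=\int\pi(R_z)\,ee^*\,\pi(R_z)\,m(dz). \]
The closure of $\{\pi(u(X))e: u\in C_0(\R)\}$ is isomorphic to $L^2(\mu)$, and $B$ vanishes on its orthogonal complement. On $L^2(\mu)$, $B$ is the integral operator with kernel
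\[ \int\frac{m(dz)}{(x-z)(y-z)}=-\frac{\vartheta(x)-\vartheta(y)}{x-y}, \]
understood as $-\vartheta'(x)$ on the diagonal. This kernel is zero on the support of $\mu\otimes\mu$, so $B=0$. Thus $\pi(\vartheta(X))$ commutes with the $\pi(Q_\zeta)$. It commutes with the $\pi(R_z)$, and it fixes $e$, so it also commutes with $\pi(\Pi)$. Since $e$ is cyclic, $\pi(\vartheta(X))=1$. It follows that the $\pi(R_z)$ are the resolvents of a bounded self-adjoint operator $\hat X$. In the same way, using the other expression in \eqref{res}, the $\pi(Q_\zeta)$ are the resolvents of a bounded self-adjoint operator $\hat P$.

Now \eqref{res} gives $[\hat X,\hat P]=i\,ee^*$. The spectral measures of $\hat X$ and $\hat P$ at $e$ are $\mu$ and $\nu$. Let $g$ be given by Theorem \ref{pincus}. By \eqref{marg}, the marginals of $g/2\pi$ have the same moments as $\mu$ and $\nu$, so they are equal to $\mu$ and $\nu$. As $0\le g\le1$, we have $t_c\le1$.
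\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
If $t_c>1$, Lemmas \ref{filter} and \ref{limit} show that $\Theta^+<0$. Then $\Lambda^+<\Lambda_*$ by Lemma \ref{reduction}.
\end{proof}

\subsection{The case of semicircle laws}

\begin{proof}[Proof of Theorem \ref{semi}]
Since $J_N(ta,b)=J_N(\sqrt t\,a,\sqrt t\,b)$, we may take the coupling constant equal to $1$ and $\mu=\nu=\sigma_v$, where $v$ is the original value of $t$. Assume $v<1/2$ and let
\[ r=\sqrt{1-4v^2},\qquad\gamma=\frac1{2v},\qquad\alpha=\frac r{2v},\qquad c=\gamma+\alpha=\frac1{\gamma-\alpha}. \]
Let $E$ be the multiplication by $e^{-\alpha|x|^2/2\hbar}$, let $M=E\cF E$ on $\cH_N$, and let $\varphi$ be the unit vector proportional to $e^{-\gamma|x|^2/2\hbar}$. By (F3), $M\varphi=M^*\varphi=c^{-d/2}\varphi$. By (F4), $M^*M$ has a positive kernel, and $\varphi$ is a positive eigenfunction. The Schur test gives $\|M\|=c^{-d/2}$.

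The positions of $\psi_0$ converge to $\sigma_{1/2}$ by Lemma \ref{shear}, so those of $\varphi$ converge to $\sigma_v$. With $\Omega=\Omega_N(\sigma_v,\delta)$, we thus have $\|\mathbf 1_\Omega\varphi-\varphi\|\to0$. For large $N$,
\[ \tfrac12c^{-d/2}\le\|\mathbf 1_\Omega M\mathbf 1_\Omega\|\le c^{-d/2}. \]
On $\Omega$ we have $E=\exp(-\kappa N^2(\alpha v/2+O(\delta)))$. Therefore
\[ \Theta^\pm=\alpha v-\tfrac12\log c=-\tfrac12(\operatorname{artanh}r-r). \]
The formula follows from Lemma \ref{reduction} and $\Sigma(\sigma_v)=\frac12\log v-\frac14$. Since $\Theta^\pm<0$, Theorem \ref{main} gives $t_c(\sigma_1,\sigma_1)\ge1/2$. The uniform law on the disc of radius $2$ gives the opposite inequality.
\end{proof}

\section{The case of independent eigenvalues}\label{iid}

In this section $\beta=2$. With $D_N(a,b)=\det(e^{iNa_jb_k})_{j,k}$, the formula of Harish-Chandra, Itzykson and Zuber reads
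\begin{equation}\label{det}
|J_N(a,b)|=\frac{\prod_{p=1}^{N-1}p!}{N^{N(N-1)/2}}\,\frac{|D_N(a,b)|}{|\Delta(a)\Delta(b)|}=e^{-(3/4+o(1))N^2}\frac{|D_N(a,b)|}{|\Delta(a)\Delta(b)|}.
\end{equation}
We will move a configuration where $|D_N|$ is large to a random one, one coordinate at a time. In each variable, $D_N$ is an \emph{exponential sum} $f(y)=\sum_{k=1}^Nc_ke^{i\lambda_ky}$ with real frequencies. The Tur\'an-Nazarov inequality \cite{Naz} states that for such a sum, an interval $I$ and a subset $E\subset I$ of positive measure,
\[ \sup_I|f|\le(A|I|/|E|)^{N-1}\sup_E|f| , \]
where $A$ is a universal constant.

\begin{lemma}\label{onevar}
For every exponential sum $f$, every $x\in\R$ and every probability density $h$,
\[ \int h\log|f|\ge\log|f(x)|-CN\Big(\log(2+|x|)+\int h(y)\log(2+|y|)dy+\log^+\|h\|_\infty\Big). \]
\end{lemma}

\begin{proof}
We may assume that $M=\sup_{[-1,1]}|f|>0$. By the Tur\'an-Nazarov inequality, $|f(x)|\le(C(1+|x|))^NM$. The same inequality shows that for $L\ge1$ and $s\le1$, the set $\{y\in[-L,L]:|f(y)|\le s^NM\}$ has measure at most $CLs$. Hence $\int_{-L}^L(M/|f|)^{1/2N}\le CL$. Summing over dyadic values of $L$,
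\[ \int(M/|f(y)|)^{1/2N}(2+|y|)^{-2}dy\le C . \]
By Jensen's inequality, the integral with respect to $h$ of the logarithm of this integrand divided by $h$ is at most $\log C$. This is the result.
\end{proof}

\begin{lemma}\label{replace}
Let $x,x'$ be random vectors of $\R^N$ with independent coordinates, of densities $p_j$ and $p_j'$. Assume that $\|p'_j\|_\infty\le M$ for all $j$, and let
\[ m=\frac1N\sum_j\|p_j-p'_j\|_1,\qquad M'=\frac1N\sum_j\int(p_j+p'_j)(y)\log^2(2+|y|)dy . \]
Then for all $b\in\R^N$,
\[ \E\log|D_N(x',b)|\ge\E\log|D_N(x,b)|-CN^2\sqrt m\,\big(\sqrt{M'}+\log(2+M)\big). \]
\end{lemma}

\begin{proof}
Couple $x_j$ and $x_j'$ maximally, independently for each $j$. They differ with probability $m_j=\frac12\|p_j-p_j'\|_1$. On this event, $x'_j$ has density $(p_j'-p_j)_+/m_j$ and is independent of $x_j$ and of the other coordinates. We replace $x_j$ by $x_j'$ for $j=1,\dots,N$. By Lemma \ref{onevar}, step $j$ decreases $\E\log|D_N|$ by at most
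\[ CN\Big(\int|p_j-p_j'|(y)\log(2+|y|)dy+m_j\log^+(M/m_j)\Big). \]
We sum over $j$ and use the Cauchy-Schwarz inequality.
\end{proof}

\begin{lemma}\label{toiid}
Let $\mu$ have a bounded density with compact support, and let $a^*\in\R^N$ be such that $W_2(\mu_{a^*},\mu)\to0$. If $a$ has law $\mu^{\otimes N}$, then for every $R$, uniformly in $b\in[-R,R]^N$,
\[ \E\log|D_N(a,b)|\ge\log|D_N(a^*,b)|-o(N^2). \]
\end{lemma}

\begin{proof}
Fix $\delta\le1$ and let $\xi$ be a vector of independent standard Cauchy variables. In each variable $a_j$, the function $e^{iRNa_j}D_N(a,b)$ is bounded and holomorphic in the upper half-plane. The logarithm of its modulus is thus at most the Poisson integral of its boundary values. We apply this to each coordinate in turn. With $\mathbf 1=(1,\dots,1)$, we get
\[ \E\log|D_N(a^*+\delta\xi,b)|\ge\log|D_N(a^*+i\delta\mathbf 1,b)|-R\delta N^2\ge\log|D_N(a^*,b)|-2R\delta N^2 , \]
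because $D_N(a^*+i\delta\mathbf 1,b)=e^{-N\delta\sum_kb_k}D_N(a^*,b)$.

Next, let $y$ have law $\mu^{\otimes N}$ and be independent of $\xi$. Since $|D_N|$ is symmetric, we may sort $y$ and $a^*$ in increasing order, and then $N^{-1}\sum_j\E|y_j-a_j^*|\to0$. Conditionally on $y$, we apply Lemma \ref{replace} to $a^*+\delta\xi$ and $y+\delta\xi$. Here $M=1/(\pi\delta)$, $M'$ is bounded, and $m\le C(\delta N)^{-1}\sum_j|y_j-a_j^*|$. The loss is therefore $o(N^2)$ for fixed $\delta$.

Up to their order, the coordinates of $y+\delta\xi$ are independent with law $\mu_\delta$, the convolution of $\mu$ with the Cauchy law of scale $\delta$. We apply Lemma \ref{replace} once more, to pass from $\mu_\delta^{\otimes N}$ to $\mu^{\otimes N}$. Now $M$ and $M'$ are bounded uniformly in $\delta$, and $m=\|\mu_\delta-\mu\|_1$ tends to $0$ with $\delta$. We let $N\to\infty$ and then $\delta\to0$.
\end{proof}

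\begin{proof}[Proof of Theorem \ref{quenched}]
The upper bound holds because $\mu_a$ and $\mu_b$ converge almost surely to $\mu$ and $\nu$ for $W_2$.

For the lower bound we may assume that $\Theta^->-\infty$. By \eqref{KN} and \eqref{det}, the kernel $K_NJ_N(a,b)\sqrt{w(a)w(b)}$ has modulus $e^{o(N^2)}|D_N(a,b)|$. The sets $\Omega_N$ have volume at most $C^N$. So the supremum of $|D_N|$ on $\Omega_N(\mu,\delta)\times\Omega_N(\nu,\delta)$ is at least $e^{-o(N^2)}O_N(\delta)$. Letting $\delta$ tend to $0$ slowly, we find $a^*,b^*$ whose empirical measures converge to $\mu,\nu$ for $W_2$ and such that
\[ \log|D_N(a^*,b^*)|\ge N^2(\Theta^--o(1)). \]
Take $R\ge1$ such that $(-R,R)$ contains both supports. The sum of $\log(2+|b_k^*|)$ over the indices with $|b_k^*|>R$ is $o(N)$. By Lemma \ref{onevar} with $h$ uniform on $[-1,1]$, we can move these coordinates into $[-1,1]$ at a total cost $o(N^2)$. We may thus assume that $b^*\in[-R,R]^N$.

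We apply Lemma \ref{toiid} in the variable $a$ and then, conditionally on $a$, in the variable $b$. This gives $\E\log|D_N(a,b)|\ge N^2(\Theta^--o(1))$. Moreover $\E\log|\Delta(a)|=\binom N2\Sigma(\mu)$, and similarly for $b$. By \eqref{det} and Lemma \ref{reduction},
\[ \liminf_{N\to\infty}N^{-2}\,\E\log|J_N(a,b)|\ge\Lambda_*+\Theta^-=\Lambda^- . \]

Finally, assume that $t_c\le1$, so that $\Lambda^\pm=\Lambda_*$, and let $Y_N=N^{-2}\log|J_N(a,b)|$. Since $Y_N\le0$, the upper bound and dominated convergence give $\E(Y_N-\Lambda_*)_+\to0$. The lower bound then gives $\E|Y_N-\Lambda_*|\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cormult}]
Let $s_j=N\theta_j+N-j=iNtb_j+\frac{N-1}2$. The formula of Gelfand and Naimark \cite{GelNai} is
\[ I_N(\bar\theta,X_N)=\prod_{p=1}^{N-1}p!\ \frac{\det(e^{a_ks_j})_{j,k}}{\Delta(e^{a_1},\dots,e^{a_N})\,\Delta(s)} . \]
Comparing it with \eqref{det}, we get
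\[ |I_N(\bar\theta,X_N)|=|J_N(ta,b)|\prod_{j<k}\frac{a_j-a_k}{2\sinh((a_j-a_k)/2)} . \]
The logarithm of each factor is a bounded continuous function of $(a_j,a_k)$. The corollary follows from Theorems \ref{main} and \ref{quenched} and the law of large numbers.
\end{proof}

\section{Conclusion and open questions}

We have shown that on the imaginary axis, spherical integrals of full rank have a strong coupling phase with an explicit free energy. Neither this free energy, once divided by $\beta$, nor the boundary of the phase depends on $\beta$. The result also says something about characters. Let $\lambda$ be a signature and let $U$ be a unitary matrix with eigenvalues $e^{ia_j}$. By Weyl's formula,
\[ |\chi_\lambda(U)\,\Delta(e^{ia_1},\dots,e^{ia_N})|=|D_N(a,b)|,\qquad b_j=(\lambda_j+N-j)/N . \]
Suppose that $\mu_a$ and $\mu_b$ converge for $W_2$ to measures $\mu$ and $\nu$ as in Theorem \ref{main}, with $t_c(\mu,\nu)>1$. Then \eqref{wbound} and \eqref{det} show that this quantity is at most $e^{-cN^2}$ for some $c>0$ and all large $N$.

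The main question that we leave open concerns $t<t_c$. For general $\mu$ and $\nu$, we have not proved that $\Lambda^-(t)=\Lambda^+(t)$, nor computed their value. For semicircle laws, the expression of Theorem \ref{semi} is analytic on the whole interval $(0,t_c)$. One may ask for which measures there is an intermediate phase, and whether the exponent $3/2$ at $t_c$ is generic.

It is also natural to expect that Theorem \ref{quenched} and Corollary \ref{cormult} hold for every $\beta$. The first would require an inequality of Tur\'an-Nazarov type for Bessel functions in one of their variables. For the second, one would have to carry out sections \ref{red} to \ref{weak} for the Heckman-Opdam transform.

\end{document}
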